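\documentclass[11pt]{article}

\usepackage[letterpaper,centering,margin=1.3in]{geometry}
\usepackage{mathptmx}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmB}{\mathrm{B}}
\newcommand{\rmC}{\mathrm{C}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmK}{\mathrm{K}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\st}{\mathrm{s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
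\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hocolim}{hocolim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Metabelian groups, excision, and the algebraic~K-theory of Lawvere theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{\vspace{-2\baselineskip}}
\begin{abstract}
\noindent
We identify the stable integral homology of the automorphism groups of the free metabelian groups. It is the homology of the algebraic K-theory of a ring spectrum whose underlying spectrum is the pullback $\rmH\bbZ\times_{\rmH\bbZ\wedge\rmH\bbZ}\rmH\bbZ$. In particular, it is finitely generated in each degree, and rationally it is an exterior algebra on the Borel classes. The main step is an excision theorem that identifies the homology of the deep congruence subgroups of these automorphism groups with that of a relative K-theory space.
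\end{abstract}

Bohmann and Szymik~\cite{BS} approach the stable homology of automorphism groups of free algebraic structures through a spectrum: a Lawvere theory $T$ with free models $T_n$ has an algebraic K-theory $\rmK(T)$, and
\[
\colim_n\rmH_*(\Aut(T_n))\cong\rmH_*(\Omega^\infty_0\rmK(T)).
\]
Among the varieties of groups, the two extreme cases behave very differently. For abelian groups we get $\rmK(\bbZ)$, whose rational homotopy was computed by Borel~\cite{Borel}. For all groups we get the sphere spectrum, by Galatius's theorem~\cite{Galatius}. In between, Szymik proved homological stability for the automorphism groups of free nilpotent groups and computed their rational stable homology~\cite{Szymik:twisted,Szymik:rational}. Those groups are arithmetic.

This paper treats the theory $\Met$ of metabelian groups, whose free models are the quotients $\Phi_n=\rmF_n/\rmF_n''$ of the free groups. For $n\geqslant4$, the group $\Aut(\Phi_n)$ is a quotient of $\Aut(\rmF_n)$, by a theorem of Bachmuth and Mochizuki~\cite{BM}. It also contains congruence subgroups over a Laurent polynomial ring whose dimension grows with $n$. As far as we know, the stable homology of these groups has not been determined before, even rationally. The answer involves the ring spectrum $\Met^\st$ that governs the stable homotopy theory of simplicial metabelian groups, as constructed by Schwede~\cite{Schwede}.

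\begin{theoremABC}\label{thmABC:main}
Stabilization induces an equivalence $\rmK(\Met)\simeq\rmK(\Met^\st)$. The underlying spectrum of the ring spectrum $\Met^\st$ is the homotopy pullback of the two unit maps:
\[
\xymatrix{
\Met^\st\ar[r]\ar[d]&\rmH\bbZ\ar[d]\\
\rmH\bbZ\ar[r]&\rmH\bbZ\wedge\rmH\bbZ.
}
\]
\end{theoremABC}

This is proved as Theorem~\ref{thm:main} and Proposition~\ref{prop:ring}. The equivalence is not formal. For the theory of all groups, the corresponding map goes from $\bbS$ to $\rmK(\bbS)$, and it is not even a rational equivalence. Theorem~\ref{thmABC:main} has the following consequences for group homology (see Corollary~\ref{cor:homology}).

\begin{theoremABC}\label{thmABC:homology}
The groups $\colim_n\rmH_d(\Aut(\Phi_n);\bbZ)$ are finitely generated, and they do not change if $\Phi_n$ is replaced by its largest nilpotent quotient of class $c$, for any $c>d$. Abelianization induces an isomorphism
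\[
\colim_n\rmH_*(\Aut(\Phi_n);\bbQ)\cong\colim_n\rmH_*(\GL_n(\bbZ);\bbQ),
\]
so that this is an exterior algebra on classes of degrees $5,9,13,\dots$
\end{theoremABC}

Thus the Borel classes, which vanish stably on $\Aut(\rmF_n)$, all survive on its quotient $\Aut(\Phi_n)$.

Most of the work goes into passing from $\Phi_n$ to its nilpotent quotients. Let $\IA(m)$ be the subgroup of $\colim_n\Aut(\Phi_n)$ that acts trivially on the nilpotent quotients of class $m$. Let $A$ be the integral Laurent polynomial ring in countably many variables, with augmentation ideal $I$. The Magnus embedding places $\IA(m)$ inside the congruence subgroup $\GL(I^m)$ of $\GL(A)$, as the stabilizer of a linear form that is not unimodular. The following is Theorem~\ref{thm:excision}.

\begin{theoremABC}\label{thmABC:excision}
For every degree $d$ and every prime field of coefficients, the inclusions induce an isomorphism
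\[
\{\rmH_d(\IA(m))\}_m\cong\{\rmH_d(\GL(I^m))\}_m
\]
of pro-abelian groups.
\end{theoremABC}

For a unimodular form, a statement of this kind underlies the excision theorems of Suslin and Wodzicki~\cite{SW,Suslin} and their extensions to towers by Corti\~nas~\cite{Cortinas} and by Geisser and Hesselholt~\cite{GH06}. We use those results as input. They do not apply directly, because $\IA(m)$ is not given as the general linear group of a ring: every new generator brings a new variable and a new entry of the form. On the principal ideal generated by one entry, the form can be split. This observation, and the resulting link with relative $\rmK_1$, is the basis of Ben-Ezra's work~\cite{Ben-Ezra} on the congruence subgroup problem for $\Phi_n$. We extend it to all homological degrees, and we remove the dependence on the number of variables by a connectivity argument.

Our results concern the colimit over $n$. We do not prove homological stability, and we make no claim about solvable groups of derived length greater than two.

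{\bf Outline.} Section~\ref{sec:metabelian} describes the groups and the ring spectrum. Section~\ref{sec:polynomial} derives vanishing results from Scorichenko's theorem, and Section~\ref{sec:nilpotent} applies them to the nilpotent quotients. In Section~\ref{sec:Morita}, we deduce a form of Morita invariance from excision, which we use in Section~\ref{sec:congruence} to prove Theorem~\ref{thmABC:excision}. Section~\ref{sec:K} completes the computation.


\section{Metabelian groups and their stable homotopy}\label{sec:metabelian}

We begin with the linear algebra that describes the free metabelian groups and their automorphisms.

Let $\bbN=\{1,2,\dots\}$, and let $V$ be the free abelian group on generators $x_i$ for $i\in\bbN$. Its group ring is $A$, and the elements $t_i=x_i-1$ generate $I$. Let $P$ be the free $A$--module with basis $(e_i)$ and coordinate forms $e_i^*$. We set
\[
\xi\colon P\longrightarrow A,\quad\xi(e_i)=t_i,\qquad N=\ker(\xi),\qquad\nu_{kl}=t_le_k-t_ke_l\in N.
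\]
For a vector $\nu$ and a linear form $\lambda$, we write $\nu\otimes\lambda$ for the map $p\mapsto\lambda(p)\nu$. Elements of $\GL(A)$ differ from the identity in finitely many entries.

For a subset $C\subseteq\bbN$, let $I_C$ be the ideal generated by the $t_i$ with $i\in C$, let $P_C$ be the span of the corresponding $e_i$, and set $N_C=N\cap P_C$. For $m\geqslant1$, the Koszul complex
\begin{equation}\label{eq:Koszul}
\cdots\longrightarrow I_C^{m-2}\otimes\Lambda^2\bbZ^{(C)}\longrightarrow I_C^{m-1}\otimes\bbZ^{(C)}\longrightarrow I_C^m\longrightarrow0
\end{equation}
is exact, where non-positive powers of an ideal mean $A$. Indeed, it comes by flat base change from the part of degree at least $m$ of the Koszul complex of $\bbZ[t_i\,|\,i\in C]$. Thus $N$ is generated by the $\nu_{kl}$, and $N_C\cap I_C^mP=I_C^{m-1}N_C$. We also have
\begin{equation}\label{eq:AR}
N\cap I_C^{m+2}P\subseteq I_C^mN.
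\end{equation}
To see this, remove the coordinates outside $C$ by subtracting vectors $a\nu_{ki}$ with $a\in I_C^{m+1}$, $i\in C$ and $k\notin C$. What remains lies in $N_C\cap I_C^{m+1}P$.

A subscript $n$ indicates that only the first $n$ generators are used. The Magnus embedding~\cite{Magnus} identifies $\Phi_n$ with the group
\begin{equation}\label{eq:Magnus}
\{(p,v)\in P_n\rtimes V_n\,|\,\xi(p)=v-1\}.
\end{equation}
Its lower central series is given by $\gamma_{m+1}\Phi_n=I_n^{m-1}N_n=N_n\cap I_n^mP_n$ for $m\geqslant1$. By Bachmuth's theorem~\cite{Bachmuth}, the automorphisms of $\Phi_n$ that induce $\alpha\in\GL_n(\bbZ)$ correspond to the $\alpha$--semilinear bijections $g$ of $P_n$ with $\xi g=\alpha\xi$. We write
\[
\Gamma=\colim_n\Aut(\Phi_n),\qquad\Gamma^{(m)}=\colim_n\Aut(\Phi_n/\gamma_{m+1}\Phi_n).
\]
Then $\Gamma$ is a subgroup of $\GL(A)\rtimes\GL(\bbZ)$, and the kernel of $\Gamma\to\Gamma^{(m)}$ is
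\[
\IA(m)=\{g\in\GL(I^m)\,|\,\xi g=\xi\}.
\]

We have $\Gamma^{(1)}=\GL(\bbZ)$. The map $\Gamma^{(m+1)}\to\Gamma^{(m)}$ is surjective, with kernel
\[
X_m=\Hom(V,L_{m+1}V),\qquad L_{m+1}V=\ker(\Sym^mV\otimes V\to\Sym^{m+1}V).
\]
Here and below, an expression such as $\Hom(V,L_{m+1}V)$ means the colimit of its values at the $V_n$ along the standard inclusions and projections. Elements of $X_m$ are matrices over $\Sym^mV=I^m/I^{m+1}$, so they have a trace. The next result is well known (compare~\cite[Sec.~5]{Satoh}), and we include the short argument.

\begin{proposition}\label{prop:layers}
The subgroup $X_m'=\IA(m)/\IA(m+1)$ of $X_m$ is all of $X_m$ if $m=1$. If $m\geqslant2$, it is the kernel of the surjective trace map $X_m\to\Sym^mV$.
\end{proposition}

\begin{proof}
The group $X_m$ is spanned by the elements $a\nu_{kl}\otimes e_i^*$, where $a$ is a monomial of degree $m-1$ in the $t_j$. Those with $i\notin\{k,l\}$ have square zero as matrices over $A$, so they lie in $X_m'$. Up to sign, the others are the $u(k,l,a)=a\nu_{kl}\otimes e_k^*$, with trace $at_l$.

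For distinct $k,k',l$, the matrix $a(\nu_{kl}+\nu_{k'l})\otimes(e_k^*-e_{k'}^*)$ has square zero. Hence the class of $u(k,l,a)$ modulo $X_m'$ is independent of $k$. The relation $t_r\nu_{kl}-t_l\nu_{kr}=t_k\nu_{rl}$ shows that it only depends on the monomial $at_l$. Therefore, the trace is surjective and $X_m'$ contains its kernel.

For $m=1$, conjugating $x_k$ by $x_l$ realizes $\pm u(k,l,1)$. For $m\geqslant2$, the determinant of an element of $\IA(m)$ is a unit of $A$ that is congruent to $1$ modulo $I^2$. It equals $1$, and so the trace vanishes on $X_m'$.
\end{proof}

We now turn to stable homotopy. Let $T$ be either $\Met$ or the theory $\Met_c$ of metabelian groups that are nilpotent of class at most $c$. For a pointed set $X$, let $T(X)$ be the free model on $X$ with the base point as its unit. The suspensions of $T_n$ among simplicial models are $\Sigma^kT_n=T(\rmS^k\wedge\{1,\dots,n\}_+)$. The ring spectrum $T^\st$ is the endomorphism ring of the suspension spectrum of $T_1$, and its underlying spectrum consists of the spaces $T(\rmS^k)$; see~\cite{Schwede}. We have $\pi_0T^\st=\bbZ$ and
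\[
\rmB\!\GL_n(T^\st)\simeq\hocolim_k\rmB\!\hAut(\Sigma^kT_n).
\]
Since passing to suspension spectra preserves sums, we get a \emph{stabilization map}
\[
\rmK(T)\longrightarrow\rmK(T^\st).
\]
It is natural in $T$, and it is an isomorphism on $\pi_0=\bbZ$. On the homology of the zero components, it is induced by $\colim_n\rmB\!\Aut(T_n)\to\rmB\!\GL(T^\st)$.

\begin{proposition}\label{prop:ring}
The spectrum $\Met^\st$ is the homotopy pullback of the two unit maps $\rmH\bbZ\to\rmH\bbZ\wedge\rmH\bbZ$. The map $\rmB\!\GL(\Met^\st)\to\rmB\!\GL(\Met_c^\st)$ is $c$--connected.
\end{proposition}

\begin{proof}
The groups $V_n$, $I_n$, $P_n$ and the complexes~\eqref{eq:Koszul} are functors of the pointed set of generators. Evaluating such a functor on spheres gives a connective spectrum, and short exact sequences give fiber sequences. A tensor product of two functors that have free abelian values and vanish on the point gives the trivial spectrum, because its value on $\rmS^k$ is $(2k-1)$--connected.

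The functors $V_n$ and $P_n=V_n\oplus(I_n\otimes V_n)$ therefore give $\rmH\bbZ$, while $I_n$ gives $\rmH\bbZ\wedge\rmH\bbZ$. The maps $v\mapsto v-1$ and $e_i\mapsto x_i-1$ induce the two units. The pullback~\eqref{eq:Magnus} is a homotopy pullback on every sphere, because the surjection $\xi\colon P_n\to I_n$ gives a Kan fibration. This proves the first claim.

The fiber of $\Met^\st\to\Met_c^\st$ comes from the functor $I_n^{c-1}N_n$. By~\eqref{eq:Koszul}, this functor has a resolution with $I_n^{c-1-s}\otimes\Lambda^{s+2}V_n$ in degree $s$. The terms with $s\leqslant c-2$ give trivial spectra. So the fiber has no homotopy below degree $c-1$, and the second claim follows.
\end{proof}


\section{Polynomial functors and stable homology}\label{sec:polynomial}

This section contains the vanishing results that we need for the homology of $\GL(\bbZ)$. From now on, homology has coefficients in a fixed prime field $\bbF$, unless others are indicated.

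Let $\bfP$ be the category of finitely generated free abelian groups. A functor on $\bfP$ or $\bfP^r$ is \emph{polynomial} if its cross effects of some order vanish, and \emph{reduced} if it vanishes at $0$. We extend functors to torsion-free abelian groups by filtered colimits. A functor on $\bfP$ is \emph{decomposable} if it is a retract of the diagonal of a polynomial functor on $\bfP^2$ that is reduced in each variable.

\begin{lemma}\label{lem:devissage}
Let $\mathbf C$ be the category of polynomial functors $\Psi(Z_1,\dots,Z_r)$ from $\bfP^r$ to $\bbF$--vector spaces, or the subcategory of those that are reduced in $Z_1$. Let $h_*$ be a homological $\delta$--functor from $\mathbf C$ to an abelian category. Suppose that $h_{p-1}=0$, and that $h_p$ vanishes on the functors in $\mathbf C$ of the form $E\otimes Z_{i_1}\otimes\dots\otimes Z_{i_d}$, where $E$ is a vector space and $d\geqslant0$. Then $h_p=0$.
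\end{lemma}

\begin{proof}
Let $\Psi$ have degree $d$. Its $d$--th cross effect is additive in each variable, so that its diagonal $\Psi'$ is a finite sum of functors of the stated form. The fold map $\Psi'\to\Psi$ has a cokernel of smaller degree, on which $h_p$ vanishes by induction. It also vanishes on the image, since $h_p(\Psi')=0$ and $h_{p-1}$ vanishes on the kernel.
\end{proof}

Scorichenko's theorem identifies the stable K-theory of $\bbZ$ with coefficients in a polynomial bifunctor $M$ on $\bfP^{\mathrm{op}}\times\bfP$ with the Hochschild homology of $\bfP$ with coefficients in $M$; see~\cite{FP,Djament}. In particular, if that Hochschild homology vanishes in all degrees, then so does $\rmH_*(\GL(\bbZ);M(V,V))$.

\begin{proposition}\label{prop:vanishing}
Let $D_1,\dots,D_r\colon\bfP\to\bfP$ be reduced polynomial functors, let $\Psi$ be a polynomial functor from $\bfP^r$ to $\bbF$--vector spaces, and set
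\[
M=\Psi(\Hom(V,D_1V),\dots,\Hom(V,D_rV)).
\]
\begin{enumerate}
\item[\upshape(a)] We have $\rmH_*(\GL(\bbZ);C(V)\otimes M)=0$ for every reduced polynomial functor $C$ from $\bfP$ to $\bbF$--vector spaces.
\item[\upshape(b)] We have $\rmH_*(\GL(\bbZ);M)=0$ if $D_1$ is decomposable and $\Psi$ is reduced in its first variable.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:devissage} and induction on the homological degree, we may assume that $\Psi=\bbF\otimes Z_{i_1}\otimes\dots\otimes Z_{i_d}$. In case~(b), one of the indices is $1$. In both cases, the coefficients are then a retract of a bifunctor
\[
(V^*)^{\otimes d}\otimes\Theta(V,\dots,V),
\]
where $\Theta$ is polynomial and reduced in each of $d+1$ variables. The Hochschild homology of this bifunctor vanishes by Pirashvili's argument, which we recall. The adjunction between sum and diagonal identifies it with
\[
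\Tor^{\bfP^{d+1}}_*\bigl((Z_0^*\oplus\dots\oplus Z_d^*)^{\otimes d},\Theta\bigr).
\]
The first functor is a sum of functors each of which is constant in some variable, and $\Theta$ is reduced in that variable. Hence these groups are zero.
\end{proof}

We say that a group $G$ \emph{has layers} $M_1,\dots,M_r$ if it is an extension of $\GL(\bbZ)$ by a group with a finite central filtration, by subgroups normal in $G$, whose quotients are the torsion-free $\GL(\bbZ)$--modules $M_j$. For $q=(q_1,\dots,q_r)$, we set
\[
M^{\langle q\rangle}=\bbF\otimes\Lambda^{q_1}M_1\otimes\dots\otimes\Lambda^{q_r}M_r.
\]

\begin{lemma}\label{lem:layers}
Let $C$ be an $\bbF[\GL(\bbZ)]$--module. If $\rmH_*(\GL(\bbZ);C\otimes M^{\langle q\rangle})=0$ for all $q$, then $\rmH_*(G;C)=0$. A filtered homomorphism over $\GL(\bbZ)$ between groups with layers is a homology isomorphism if it induces isomorphisms on $\rmH_*(\GL(\bbZ);M^{\langle q\rangle})$ for all $q$.
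\end{lemma}

\begin{proof}
The homology of a torsion-free abelian group is its exterior algebra. Apply the Hochschild--Serre spectral sequence to one layer at a time.
\end{proof}

\begin{proposition}\label{prop:image}
The inclusion $\Gamma/\IA(m)\to\Gamma^{(m)}$ is a homology isomorphism. Moreover, $\rmH_*(\Gamma/\IA(m);C(V))=0$ for every reduced polynomial functor $C$ from $\bfP$ to $\bbF$--vector spaces.
\end{proposition}

\begin{proof}
The two groups have the layers $X_j'$ and $X_j$, for $j<m$. By Proposition~\ref{prop:layers}, each quotient $X_j/X_j'$ is $0$ or $\Sym^jV$. Thus $X^{\langle q\rangle}$ has a finite filtration that starts with $X'^{\langle q\rangle}$ and whose other quotients are of the form $C'(V)\otimes X'^{\langle q'\rangle}$, where $C'$ is reduced polynomial and $\sum q_j'<\sum q_j$.

By Proposition~\ref{prop:vanishing}(a), the homology of $\GL(\bbZ)$ with coefficients in $C(V)\otimes X^{\langle q\rangle}$ vanishes. By induction on $\sum q_j$, the same holds for $C(V)\otimes X'^{\langle q\rangle}$, for all $C$. It then holds for $X^{\langle q\rangle}/X'^{\langle q\rangle}$ as well. Both claims follow from Lemma~\ref{lem:layers}.
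\end{proof}


\section{The nilpotent quotients}\label{sec:nilpotent}

We next compare the groups $\Gamma^{(c)}$ with their stabilizations. Functor homology enters much as it does in Szymik's rational computation~\cite{Szymik:rational}.

\begin{proposition}\label{prop:nilpotent}
The map $\rmB\Gamma^{(c)}\to\rmB\!\GL(\Met_c^\st)$ is a homology isomorphism.
\end{proposition}

\begin{proof}
Let $T=\Met_c$. It suffices to show that $\rmB\Gamma^{(c)}\to\colim_n\rmB\!\hAut(\Sigma^kT_n)$ is a homology isomorphism for each $k\geqslant1$. We use the model $\rmS^k=\Delta^k/\partial\Delta^k$ and argue one simplicial degree $p$ at a time.

For a simplicial group $Y$ that is trivial below degree $k$, let $Y^{(p)}$ be the group of pointed maps $\rmS^k\wedge\Delta^p_+\to Y$. This construction is exact, since a surjection induces a Kan fibration of $k$--fold loop spaces that is surjective on vertices. The reduced normalized chain complex of $\rmS^k\wedge\Delta^p_+$ is the sum of $\bbZ$ in degree $k$ and finitely many complexes of the form $\bbZ\xrightarrow{=}\bbZ$. So, for abelian $Y$, the group $Y^{(p)}$ is naturally a finite sum of terms of the normalized complex of $Y$, and these are natural retracts of the groups $Y_q$.

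For a reduced polynomial functor $D\colon\bfP\to\bfP$, set
\[
D^{(p)}(Z)=D(Z\otimes\widetilde\bbZ\rmS^k)^{(p)}.
\]
The identity functor is unchanged by this operation. In general, the assembly map $D(Z)\otimes\widetilde\bbZ\rmS^k\to D(Z\otimes\widetilde\bbZ\rmS^k)$ is injective, and in each degree its cokernel is a sum of diagonals of cross effects of order at least two. It induces a map $D\to D^{(p)}$ that is split by restriction to a vertex. Hence $D^{(p)}=D\oplus D'$ with $D'$ decomposable.

The $p$--simplices of the simplicial endomorphism monoid of $\Sigma^kT_n$ are the $n$--tuples in $(\Sigma^kT_n)^{(p)}$. By the case of the identity functor, each of them acts on the abelianization through an integer matrix. Since $\Sigma^kT_n$ is degreewise free in a nilpotent variety, the simplex is invertible if and only if this matrix is. Therefore, $\hAut(\Sigma^kT_n)$ is modeled by the simplicial automorphism group.

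Filter by the lower central series and let $n$ go to infinity. The resulting group of $p$--simplices has the layers
\[
\Hom(V,L_j^{(p)}V)=\Hom(V,L_jV)\oplus\Hom(V,L_j'V),\qquad2\leqslant j\leqslant c,
\]
and $\Gamma^{(c)}$ maps to it by the inclusions of the first summands. In a tensor product of exterior powers of these layers, each complementary summand involves a positive exterior power of some $\Hom(V,L_j'V)$. Its homology vanishes by Proposition~\ref{prop:vanishing}(b). By Lemma~\ref{lem:layers}, we have a homology isomorphism in each simplicial degree, and hence on realizations.
\end{proof}


\section{Excision and Morita invariance for congruence subgroups}\label{sec:Morita}

In this section, we recall the homological form of the excision theorem and extend it to groups that are defined by bilinear pairings.

An inverse system of abelian groups is \emph{pro-zero} if each term receives a zero transition map from some later term. A map of inverse systems of groups or spaces is a \emph{pro-homology equivalence} if its kernels and cokernels on each $\rmH_d$ are pro-zero. Two descending sequences of subgroups are \emph{interleaved} if every term of either contains a term of the other; they then define the same pro-group. We use spectral sequences in the abelian category of pro-abelian groups.

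Let $\fa$ be an ideal in a unital ring $B$, and let $\GL(\fa)$ be the kernel of $\GL(B)\to\GL(B/\fa)$. We write $F(B,\fa)$ for the zero component of the homotopy fiber of $\Omega^\infty\rmK(B)\to\Omega^\infty\rmK(B/\fa)$. Its fundamental group is $\rmK_1(B,\fa)=\GL(\fa)/\rmE(B,\fa)$. The ideal is \emph{pro Tor-unital} if $\{\Tor_i^B(B/\fa^m,B/\fa^m)\}_m$ is pro-zero for all $i>0$. By~\cite[Thm.~0.2]{Morrow}, it is equivalent to require this of $\{\Tor_i^{\bbZ\ltimes\fa^m}(\bbZ,\bbZ)\}_m$. Quasi-regular ideals in commutative rings are pro Tor-unital~\cite[Ex.~1.4]{Morrow}. These include the ideals $I_C$ of $A$ and the ideals generated by one non-zero-divisor.

\begin{theorem}[\cite{Suslin,Cortinas,GH06}]\label{thm:GH}
If $\fa$ is pro Tor-unital, then the maps $\rmB\!\GL(\fa^m)\to F(B,\fa^m)$ form a pro-homology equivalence.
\end{theorem}

For $\bbF=\bbF_p$, this is~\cite[Prop.~1.3]{GH06}. The rational case is the corresponding step in Corti\~nas's extension of the Suslin--Wodzicki theorem~\cite[Sec.~3]{Cortinas}; see also~\cite[Sec.~3]{GH11} for the integral form of the argument.

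We need the same statement for certain subgroups. Given compatible homomorphisms from the groups $\rmK_1(B,\fa^m)$ to a tower of abelian groups $\Delta_m$, we denote kernels of the resulting maps to $\Delta_m$, and the corresponding connected coverings, by a superscript $\Delta$.

\begin{corollary}\label{cor:covers}
If $\fa$ is pro Tor-unital, then the maps $\rmB\!\GL(\fa^m)^\Delta\to F(B,\fa^m)^\Delta$ form a pro-homology equivalence. On homology, they are invariant under conjugation by $\GL(B)$.
\end{corollary}

\begin{proof}
We may assume that the maps to $\Delta_m$ are surjective. The deck group $\Delta_m$ acts trivially on the homology of the target, which covers an H-space. It acts trivially on the homology of the source too. Indeed, on a given class, conjugation by $g$ agrees with conjugation by $g\oplus g^{-1}\in\rmE(B,\fa^m)$ if the second block is placed far enough out. So the square of the augmentation ideal of $\Delta_m$ annihilates the relative homology.

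Suppose that the relative homology is pro-zero below degree $d$. By Theorem~\ref{thm:GH} and the spectral sequence of the coverings, its coinvariants in degree $d$ are pro-zero. Thus each term receives a transition map whose image lies in the multiples of the augmentation ideal, and a composite of two such maps is zero.

Finally, conjugation by $\GL(B)$ corresponds to fiber transport on $F(B,\fa^m)$. In a fibration of infinite loop spaces with connected fiber, this is homotopic to the identity.
\end{proof}

For rectangular matrices $X$ and $Y$ such that $w=1+YX$ is invertible, we have Vaserstein's identity~\cite{Vaserstein}
\begin{equation}\label{eq:Vaserstein}
\begin{pmatrix}1&X\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\Y&1\end{pmatrix}
=
\begin{pmatrix}1&0\\w^{-1}Y&1\end{pmatrix}
\begin{pmatrix}1+XY&0\\0&w^{-1}\end{pmatrix}
\begin{pmatrix}1&Xw^{-1}\\0&1\end{pmatrix}.
\end{equation}
If $X$ has entries in an ideal, it shows that $1+XY$ and $1+YX$ have the same class in the relative $\rmK_1$.

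For the rest of this section, $B$ is commutative and $\fc$ is a pro Tor-unital ideal in it.

\begin{definition}
Consider pairs $(Q,M)$ of $B$--modules, with $Q$ free, together with a bilinear map $(q,u)\mapsto q(u)$ to $B$. A \emph{morphism} is a pair of linear maps $Q\to Q'$ and $M\to M'$ that preserves the bilinear maps. The \emph{standard pairings} are $(B^k,B^k)$ and their union $(B^\infty,B^\infty)$, with the usual bilinear map. A \emph{pairing} is a pair $(Q,M)$ that admits a morphism to $(B^\infty,B^\infty)$.
\end{definition}

The module $M\otimes_BQ$ is a non-unital ring, with $(u\otimes q)(u'\otimes q')=q(u')\,u\otimes q'$. We write $\GL(Q,M;m)$ for the group of invertible elements $1+a$ with $a\in\fc^mM\otimes_BQ$. This group is functorial in the pairing, and the standard pairings give the groups $\GL_k(\fc^m)$ and $\GL(\fc^m)$. There is a homomorphism
\[
\GL(Q,M;m)\longrightarrow\rmK_1(B,\fc^m),\qquad1+\sum_ru_r\otimes q_r\longmapsto[\,\delta_{rs}+q_r(u_s)\,].
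\]
By~\eqref{eq:Vaserstein}, this is the class of the image under any morphism to the standard pairing. Thus it is well-defined and compatible with all morphisms, and the subgroups $\GL(Q,M;m)^\Delta$ are functorial as well.

\begin{proposition}\label{prop:Morita}
Let $(Q,M)$ be a pairing with the following properties.
\begin{enumerate}
\item[\upshape(i)] The towers $\{\Tor_i^B(\fc^mM,B/\fc^m)\}_m$ are pro-zero for all $i\geqslant0$.
\item[\upshape(ii)] There are infinite sequences $q_f\in Q$ and $u_f\in M$ with $q_f(u_{f'})=\delta_{ff'}$, such that each element of $M$ is annihilated by almost all $q_f$.
\end{enumerate}
Then every morphism $\pi\colon(Q,M)\to(B^\infty,B^\infty)$ induces a pro-homology equivalence $\GL(Q,M;m)^\Delta\to\GL(\fc^m)^\Delta$.
\end{proposition}

Condition~(i) holds when $M$ is free. In~(ii), an element of $Q$ is allowed to pair non-trivially with infinitely many $u_f$, and this will happen in our application.

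\begin{proof}
The sequences in~(ii) define a morphism $\varphi\colon(B^\infty,B^\infty)\to(Q,M)$. On each $\GL_k(\fc^m)$, the composite $\pi\varphi$ is conjugate in $\GL(B)$ to the standard inclusion. By Corollary~\ref{cor:covers}, it induces a pro-homology equivalence. It remains to show that $\varphi$ has a pro-zero cokernel on $\rmH_d$.

Let $B'=B\ltimes(M\otimes_BQ)$, with the ideal $\fa=\fc M\otimes_BQ$ and the idempotent $e=u_1\otimes q_1$. Then $eB'\cong Q$ and $\fa^m=\fc^mM\otimes_BeB'$. As $eB'$ is free over $B$ and projective over $B'$, we have
\[
\Tor_{i+1}^{B'}(B'/\fa^m,B'/\fa^m)\cong\Tor_i^{B'}(\fa^m,B'/\fa^m)\cong\Tor_i^B(\fc^mM,Q/\fc^mQ).
\]
By~(i), the ideal $\fa$ is pro Tor-unital. The group $\GL(\fa^m)$ is the one attached to the orthogonal sum of countably many copies of $(Q,M)$, and $\GL(B')$ acts on it through automorphisms of that pairing. So the map to $\rmK_1(B,\fc^m)$ factors through $\rmK_1(B',\fa^m)$, and Corollary~\ref{cor:covers} applies. Given $m$, there is therefore an $m'$ such that the inclusions of the first and of the second copy induce the same map
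\[
\rmH_d(\GL(Q,M;m')^\Delta)\longrightarrow\rmH_d(\GL(\fa^m)^\Delta).
\]

Let $x\in\rmH_d(\GL(Q,M;m)^\Delta)$ come from level $m'$. Apply the identity to the first copy and $\pi$ to all the others. We find that the image of $x$ for the orthogonal sum $(Q,M)\perp(B^\infty,B^\infty)$ comes from the second summand. Only finitely many elements are involved in this statement. Hence there are a finitely generated sub-pairing $(Q_0,M_0)$, a class $x_0\in\rmH_d(\GL(Q_0,M_0;m)^\Delta)$ that maps to $x$, and an integer $k$ such that the image of $x_0$ for $(Q_0,M_0)\perp(B^k,B^k)$ comes from the second summand.

Choose disjoint sets $W_0,\dots,W_d$, each consisting of $k$ indices $f$ with $q_f(M_0)=0$. For $E\subseteq\{0,\dots,d\}$, define a morphism $\iota_E\colon(Q_0,M_0)\to(Q,M)$ by the inclusion of $M_0$ and by
\[
q\longmapsto q-\sum_{s\in E}\sum_{f\in W_s}q(u_f)\,q_f.
\]
Then $(\iota_\emptyset)_*x_0=x$. If $s\in E$, the image of $\iota_E$ is orthogonal to the $q_f$ and $u_f$ with $f\in W_s$, so that $\iota_E$ extends to $(Q_0,M_0)\perp(B^k,B^k)$. It follows that $(\iota_E)_*x_0$ lies in the image of $\varphi_*$ whenever $E$ is non-empty. We finish by showing that
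\begin{equation}\label{eq:alternating}
\sum_E(-1)^{|E|}(\iota_E)_*x_0=0.
\end{equation}

Consider the pairing $(Q_0\oplus Q_0^{d+1},M_0)$ in which the extra summands pair trivially with $M_0$. Let $p_E$ be its endomorphism that annihilates the extra summands not indexed by $E$. Then $\iota_E$ is the composite of the diagonal, the projection $p_E$, and a morphism that is independent of $E$. The group of this pairing is
\[
\GL(Q_0,M_0;m)^\Delta\ltimes Z^{d+1},\qquad Z=\fc^mM_0\otimes_BQ_0.
\]
Up to sign, $\sum_E(-1)^{|E|}(p_E)_*$ is the idempotent that projects its homology onto the cross effect in the $d+1$ copies of $Z$. By the K\"unneth theorem, this idempotent vanishes on $\rmH_q(Z^{d+1})$ for $q\leqslant d$. By the Hochschild--Serre spectral sequence, it vanishes on $\rmH_d$ of the semi-direct product. This proves~\eqref{eq:alternating}.
\end{proof}


\section{Congruence subgroups for metabelian groups}\label{sec:congruence}

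We now prove Theorem~\ref{thmABC:excision}. Fix a partition $\bbN=U\sqcup W$ into two infinite sets, and let $J=I_U$. We first work with the ideal $J$ instead of $I$, and with matrices that move only a prescribed finite set of the basis vectors indexed by $U$. The bounds obtained in this way depend on the size of that set. We then show that, in degree $d$, only sets with at most $d$ elements matter.

For a subset $S\subseteq\bbN$ and an ideal $\fa$ in $A$ or in a quotient of $A$, we set
\[
G_S(\fa)=\{g\in\GL(\fa)\,|\,\xi g=\xi\text{ and }ge_i=e_i\text{ for all }i\notin S\}.
\]

\begin{lemma}\label{lem:fixed}
Let $\bbN=S\sqcup C$ with $S$ infinite, and let $\fc=I_C$. Then the inclusions $G_S(\fc^m)\to\GL(\fc^m)$ form a pro-homology equivalence.
\end{lemma}

\begin{proof}
Let $Q$ be the span of the $e_i^*$ with $i\in S$, and write $\GL_S$ for matrices indexed by $S$. The torsion-free abelian group $Z_m=\fc^mN_C\otimes_AQ$ is a module over $\GL_S(\fc^m)$ through $Q$. By~\eqref{eq:Koszul}, the module $\fc^mN_C$ is the kernel of a surjection $\fc^{m+1}P_C\to\fc^{m+2}$, so that $N_C$ satisfies condition~(i) of Proposition~\ref{prop:Morita}. Applied to $(Q,P_S\oplus N_C^r)$, that proposition shows that the projection
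\begin{equation}\label{eq:split}
\GL_S(\fc^m)\ltimes Z_m^r\longrightarrow\GL_S(\fc^m)
\end{equation}
is a pro-homology equivalence for each $r$.

We claim that $h_p(\Psi)=\{\rmH_p(\GL_S(\fc^m);\Psi(Z_m))\}_m$ is pro-zero for every reduced polynomial functor $\Psi$ to $\bbF$--vector spaces. Assume this below degree $p$. For $r\geqslant1$, consider the summand of the spectral sequence of~\eqref{eq:split} given by the cross effect in the $r$ copies of $Z_m$. Its abutment is pro-zero. Its lowest row is $h_*(\bbF\otimes Z^{\otimes r})$, and all its rows have reduced polynomial coefficients. The term in position $p$ of the lowest row receives no differentials, and the differentials that leave it have pro-zero targets. So this term is pro-zero, and Lemma~\ref{lem:devissage} proves the claim.

Let $G_m$ be the subgroup of $G_S(\fc^m)$ whose $S\times S$ block lies in $\GL_S(\fc^{m+1})$. These groups are interleaved with the $G_S(\fc^m)$. Since $\xi(\fc^mP_C)=\fc^{m+1}$, every such block can be completed, by rows indexed by $C$, to a matrix that preserves $\xi$. We get extensions
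\[
1\longrightarrow Z_{m-1}\longrightarrow G_m\longrightarrow\GL_S(\fc^{m+1})\longrightarrow1.
\]
By the claim, the projection $G_S(\fc^m)\to\GL_S(\fc^m)$ is a pro-homology equivalence. This projection and the inclusion into $\GL(\fc^m)$ both factor through $\GL(Q,P;m)$. By Proposition~\ref{prop:Morita}, the maps from that group to $\GL_S(\fc^m)$ and to $\GL(\fc^m)$ are pro-homology equivalences, and the result follows.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $W\subseteq S$ and $j\in U\cap S$. Let $B$ be a quotient of $A$ in which $z=t_j$ is a non-zero-divisor. For every tower $\Delta$ of quotients of the groups $\rmK_1(B,z^bB)$, the inclusions $G_S(z^bB)^\Delta\to\GL(z^bB)^\Delta$ form a pro-homology equivalence.
\end{lemma}

\begin{proof}
Let $P^\sharp$ be the free $B$--module obtained by replacing the basis vector $e_j$ by $z^{-1}e_j$. The congruence subgroups for the two bases are interleaved, with a shift by one, and~\eqref{eq:Vaserstein} shows that this respects the classes in relative $\rmK_1$. We may therefore work with $P^\sharp$.

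On $P^\sharp$, the form $\xi$ is unimodular. Its kernel $N^\sharp$ is free on the vectors $u_i=e_i-t_iz^{-1}e_j$ for $i\neq j$. Let $Q^\sharp$ be the span of the coordinate forms of $P^\sharp$ indexed by $S$. The stabilizer in question is now $\GL(Q^\sharp,N^\sharp;b)$, for $\fc=zB$. The forms $e_f^*$ and the vectors $u_f$ with $f\in W$ satisfy condition~(ii), so that Proposition~\ref{prop:Morita} applies.
\end{proof}

\begin{proposition}\label{prop:finite}
For every finite subset $T\subseteq U$, the inclusions $G_{W\cup T}(J^m)\to\GL(J^m)$ form a pro-homology equivalence.
\end{proposition}

\begin{proof}
Let $S=W\cup T$. We prove the statement for the ideals $I_C$ with $U\setminus T\subseteq C\subseteq U$ in place of $J$, adding one element to $C$ at a time. Lemma~\ref{lem:fixed} starts the induction. Suppose that the statement holds for $\fb=I_C$, and let $z=t_j$ with $j\in U\setminus C$. The ideals
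\[
\fa_{a,b}=\fb^a+z^bA
\]
are cofinal with the powers of $I_{C\cup\{j\}}$, and we use inverse systems indexed by $(a,b)$.

The element $z$ is a non-zero-divisor in $B_a=A/\fb^a$. Let $\Delta_{a,b}$ be the cokernel of $\rmK_1(A,\fa_{a,b})\to\rmK_1(B_a,z^bB_a)$. Relative elementary matrices lift, so the image of $\GL(\fa_{a,b})$ in $\GL(B_a)$ is $\GL(z^bB_a)^\Delta$. We have a map of extensions
\[
\xymatrix@R=16pt{
G_S(\fb^a)\ar[r]\ar[d]&G_S(\fa_{a,b})\ar[r]\ar[d]&\overline G_{a,b}\ar[d]\\
\GL(\fb^a)\ar[r]&\GL(\fa_{a,b})\ar[r]&\GL(z^bB_a)^\Delta,
}
\]
where $\overline G_{a,b}$ denotes the image. By the induction hypothesis and Corollary~\ref{cor:covers}, the homology of both kernels is pro-isomorphic, equivariantly, to $\rmH_*(F(A,\fb^a))$ with the trivial action. It is therefore enough to show that the right hand map is a pro-homology equivalence. That map factors through $G_S(z^bB_a)^\Delta$, and Lemma~\ref{lem:principal} applies for each $a$. So it suffices to prove the following lifting statement: for $b'$ large compared to $b$, the image of $G_S(z^{b'}B_{a+1})^\Delta$ in $\GL(B_a)$ lies in $\overline G_{a,b}$.

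Let $g$ be an element of this image. It has a lift $\gamma\in\GL(\fa_{a+1,b'})$. Re-index $\gamma$ by $W$. The entries of $\xi\gamma-\xi$ lie in $\xi(\fa_{a,b'-1}P_U)$, so that we can add rows indexed by $U$ to obtain an element of $G_W(\fa_{a,b'-1})$ with the same class in $\rmK_1$. After dividing by its image, we may assume that $g\in G_S(z^{b'-1}B_a)$ has trivial class in $\rmK_1(B_a,z^{b'-1}B_a)$.

We use the notation from the proof of Lemma~\ref{lem:principal}; the pairing $(Q^\sharp,N^\sharp)$ over $B_a$ is the reduction of the one over $A$. For $b'$ large, we can write $g$ as the reduction of $1+XY$, where $X$ is a row of $k$ vectors in $z^{b+1}N^\sharp$ and $Y$ is a column of $k$ forms in $z^{b+1}Q^\sharp$, both over $A$. Choose $k$ indices $f\in W$ with $e_f^*X=0$. Let $\sigma$ be the row of the corresponding $u_f$, let $\rho$ be the column of the $e_f^*$, and set $Y'=Y-Y\sigma\rho$. Then
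\[
\rho\sigma=1,\qquad\rho X=0,\qquad Y'\sigma=0,\qquad Y'X=YX.
\]
For every $k\times k$ matrix $\mu$ over $A$, the matrices $X\mu\rho$ and $\sigma\mu Y'$ have square zero. Thus $1+X\mu\rho$ and $1+\sigma\mu Y'$ belong to $G_S(z^bA)$, and we call their reductions special. Since
\[
1+XY'=(1-X(Y\sigma)\rho)(1+XY),
\]
it suffices to lift the reduction of $1+XY'$.

Apply~\eqref{eq:Vaserstein} over $B_a$ to $X$ and $Y'$, using the decomposition given by the idempotent $\sigma\rho$. It expresses $1+XY'$ as a product of special elements and $1+\sigma(w-1)\rho$, where $w=1+YX$. The class of $w$ in $\rmK_1(B_a,z^{b+1}B_a)$ is trivial, so $w$ lifts to $\rmE(A,z^{b+1}A)$. Embedding that lift by means of the $u_f$ and $e_f^*$ with $f\in W$ gives an element of $G_S(z^bA)$. Hence $g$ lies in $\overline G_{a,b}$.
\end{proof}

To remove the finiteness assumption, we use two other sequences of subgroups. For $T\subseteq U$, let $G_T[m]$ consist of the $g\in\GL(A)$ such that $(g-1)e_i$ lies in $J^mN$ for all $i$ and is zero for $i\in U\setminus T$. Let $G_T\langle m\rangle$ be the subgroup on which, in addition, $(g-1)e_i\in J^{3m}N$ for $i\in T$. These are groups because they preserve each $J^kN$. By~\eqref{eq:AR}, both sequences are interleaved with the $G_{W\cup T}(J^m)$.

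\begin{lemma}\label{lem:transitive}
Let $T\subseteq U$ be finite, let $j\in T$, and let $k\geqslant\max(2m+2,|T|+1)$. Suppose that $u\in e_j+J^kN$, and that $\lambda(u)=1$ for a finite linear combination $\lambda$ of the $e_i^*$ with $i\in W\cup T$. Then $u=he_j$ for some $h\in G_T[m]$.
\end{lemma}

\begin{proof}
A monomial of degree $k$ in the generators of $J$ is divisible by $t_i$ for some $i\in U\setminus T$, or by $t_i^2$ for some $i\in T$. We can thus write
\[
u-e_j=\sum_rt_{i_r}^{\epsilon_r}a_r\nu_r,\qquad i_r\in U,\quad a_r\in J^m,\quad\nu_r\in J^mN,
\]
where $\epsilon_r=2$ if $i_r\in T$ and $\epsilon_r=1$ otherwise. Choose distinct indices $f_r\in W$ at which $u$, $\lambda$ and all $\nu_s$ have coordinate zero, and set $\sigma_r=t_{i_r}^{\epsilon_r-1}a_r\nu_{f_ri_r}$.

We can add $\sigma_1$ to $u$ by a transvection $p\in G_T[m]$. Writing $i=i_1$ and $f=f_1$, we take
\[
p=1+\sigma_1\otimes\lambda\quad\text{if }i\notin T,\qquad
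p=1+a_1\nu_{fi}\otimes\bigl(t_i\lambda+t_f\lambda(e_i)e_f^*\bigr)\quad\text{if }i\in T.
\]
In both cases, the form vanishes on the vector. The form $\lambda p^{-1}$ takes the value $1$ on $u+\sigma_1$, and the only new index that it can involve is $f_1$. So we can continue, and $u$ lies in the orbit of $u+\sum\sigma_r$. In the same way, starting from the form $e_j^*$, we see that $e_j$ lies in the orbit of $e_j+\sum\sigma_r$. Finally, the element $1-\sum\nu_r\otimes e_{f_r}^*$ of $G_T[m]$ sends $u+\sum\sigma_r$ to $e_j+\sum\sigma_r$.
\end{proof}

The \emph{support} of a simplex in the bar complex $\rmC_*(G_U\langle m\rangle)$ is the set of $i\in U$ such that one of its entries moves $e_i$. For a finite set $T\subseteq U$, let
\[
\rmC^T(m)=\rmC_*(G_T\langle m\rangle)\Big/\sum_{T'\subsetneq T}\rmC_*(G_{T'}\langle m\rangle).
\]
This complex is spanned by the simplices with support exactly $T$. It is a model for the total cofiber of the cube $T'\mapsto\rmC_*(G_{T'}\langle m\rangle)$, indexed by the subsets of $T$.

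\begin{proposition}\label{prop:connectivity}
For $m\geqslant2$, we have $\rmH_d(\rmC^T(m))=0$ whenever $d<|T|$.
\end{proposition}

\begin{proof}
Fix $m$ and $T$, and write $G=G_T\langle m\rangle$. For $k\geqslant3m$, this group acts on the sets
\[
\Omega_j=(e_j+J^{3m}N)/J^kN,\qquad j\in T.
\]
We first show that $G_{\{j\}}\langle m\rangle$ is transitive on $\Omega_j$. Given $u\in e_j+J^{3m}N$, choose a finite set $D\subseteq U$ with $j\in D$ and $e_j^*(u)-1\in I_D$. Choose distinct $f_i\in W$ at which $u$ has coordinate zero, and replace $u$ by $u+\sum_{i\in D}t_i^k\nu_{f_ii}$, which has the same class. Its $j$--th coordinate lies in $1+I_D$, and its $f_i$--th coordinate is $t_i^{k+1}$. These coordinates generate the unit ideal. Lemma~\ref{lem:transitive}, for the set $\{j\}$, gives $h\in G_{\{j\}}[m]$ with $he_j=u$, and this $h$ lies in $G_{\{j\}}\langle m\rangle$.

Since $G_{\{j\}}\langle m\rangle$ fixes $e_i$ for all other $i\in T$, the group $G$ is transitive on the product of the $\Omega_j$. For $T'\subseteq T$, let $H_{T'}(k)$ be the stabilizer of the classes of the $e_j$ with $j\in T\setminus T'$. Then
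\[
G/H_{T'}(k)=\prod_{j\in T\setminus T'}\Omega_j.
\]
By Shapiro's lemma, the total cofiber of the cube $T'\mapsto\rmC_*(H_{T'}(k))$ is the $|T|$--fold suspension of the chains of $G$ with coefficients in $\bigotimes_{j\in T}\ker(\bbF[\Omega_j]\to\bbF)$. It has no homology below degree $|T|$. It therefore suffices to show that the maps from the constant tower $G_{T'}\langle m\rangle$ to $\{H_{T'}(k)\}_k$ are pro-homology equivalences.

The subgroup $G_T[k]$ is normal in $G$, and $H_{T'}(k)$ contains $G_{T'}\langle m\rangle\cdot G_T[k]$. Conversely, this product contains $H_{T'}(k')$ for large $k'$. Indeed, for $g\in H_{T'}(k')$ and $j\in T\setminus T'$, apply Lemma~\ref{lem:transitive} to $u=ge_j$ and $\lambda=e_j^*g^{-1}$. We get $h\in G_T[k'']$ such that $h^{-1}g$ fixes $e_j$, where $k''$ tends to infinity with $k'$. Now repeat this with $h^{-1}g$ and $T\setminus\{j\}$.

We may thus replace $H_{T'}(k)$ by $G_{T'}\langle m\rangle\cdot G_T[k]$. This group and $G_{T'}\langle m\rangle$ are extensions of the same quotient, with kernels $G_T[k]$ and $G_{T'}[k]$. The inclusion of the kernels is a pro-homology equivalence by Proposition~\ref{prop:finite}, and the Hochschild--Serre spectral sequence finishes the proof.
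\end{proof}

\begin{theorem}\label{thm:excision}
The inclusions $\IA(m)\to\GL(I^m)$ form a pro-homology equivalence.
\end{theorem}

\begin{proof}
Filter the complex $\rmC_*(G_U\langle m\rangle)/\rmC_*(G_\emptyset\langle m\rangle)$ by the size $r\geqslant1$ of the support. The quotients are the sums
\[
\bigoplus_{|T|=r}\rmC^T(m).
\]
By Proposition~\ref{prop:connectivity}, only those with $r\leqslant d$ contribute to $\rmH_d$. By Proposition~\ref{prop:finite}, all edges in the cube for $T$ are pro-homology equivalences, so that $\{\rmH_d(\rmC^T(m))\}_m$ is pro-zero for $T\neq\emptyset$. Permutations of $U$, acting on variables and basis vectors alike, identify these towers for all $T$ of the same size. Hence their sum is pro-zero too. It follows that $G_\emptyset\langle m\rangle\to G_U\langle m\rangle$ is a pro-homology equivalence. By Proposition~\ref{prop:finite} for $T=\emptyset$, so is $G_\bbN(J^m)\to\GL(J^m)$.

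Given $d$ and $m$, choose $m'$ such that
\[
\rmH_d(\GL(J^{m'}),G_\bbN(J^{m'}))\longrightarrow\rmH_d(\GL(J^m),G_\bbN(J^m))
\]
is zero. The same $m'$ works for all partitions of $\bbN$ into two infinite sets, since these are conjugate under permutations. A relative $d$--cycle of the pair $(\GL(I^{m'}),\IA(m'))$ involves only finitely many variables. If we choose $U$ to contain their indices, it is a relative cycle of $(\GL(J^{m'}),G_\bbN(J^{m'}))$. It bounds at the level of $J^m$, and hence also in $(\GL(I^m),\IA(m))$.
\end{proof}


\section{The algebraic K-theory of metabelian groups}\label{sec:K}

Theorem~\ref{thm:excision} reduces the homology of the groups $\IA(m)$ to relative K-theory. The latter depends covariantly and polynomially on $V$, and so it contributes nothing to the homology of $\Gamma$.

\begin{lemma}\label{lem:covariant}
For $q>0$, the $\GL(\bbZ)$--module $\rmH_q(F(A,I^m))$ is the value at $V$ of a reduced polynomial functor on $\bfP$.
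\end{lemma}

\begin{proof}
For $Z\in\bfP$, let $I_Z$ be the augmentation ideal of $\bbZ[Z]$. The functor in question is $\rmH_q(F(\bbZ[Z],I_Z^m))$. It is reduced, and it commutes with filtered colimits.

Polynomial functors to abelian groups are closed under subquotients, extensions, tensor products, $\Tor$, and the formation of the homology of Eilenberg--Mac Lane spaces. By Serre's argument with classes of groups, a functor to connected infinite loop spaces has polynomial homotopy groups if and only if it has polynomial integral homology groups. By the long exact sequence, it is therefore enough to show that the groups $\rmK_i(\bbZ[Z])$ and $\rmK_i(\bbZ[Z]/I_Z^m)$ are polynomial in $Z$ for $i\geqslant1$.

For the first, the fundamental theorem~\cite{Quillen} gives $\rmK(\bbZ[Z])\simeq\rmK(\bbZ)\wedge\rmB Z_+$, and the homology of $\rmB Z$ is $\Lambda^*Z$. For the second, the group $\GL(\bbZ[Z]/I_Z^m)$ has the layers $\mathrm M_\infty(\bbZ)\otimes\Sym^jZ$ for $1\leqslant j<m$. So its homology is polynomial in $Z$ by the Hochschild--Serre spectral sequence.
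\end{proof}

\begin{theorem}\label{thm:main}
The stabilization map $\rmK(\Met)\to\rmK(\Met^\st)$ is an equivalence of spectra.
\end{theorem}

\begin{proof}
Consider the spectral sequences
\[
\rmH_p(\Gamma/\IA(m);\rmH_q(\IA(m)))\Longrightarrow\rmH_{p+q}(\Gamma).
\]
By Theorems~\ref{thm:excision} and~\ref{thm:GH}, the maps $\rmH_q(\IA(m))\to\rmH_q(F(A,I^m))$ form a pro-isomorphism. They are equivariant for $\Gamma\subseteq\GL(A)\rtimes\GL(\bbZ)$, and $\GL(A)$ acts trivially on the targets. By Lemma~\ref{lem:covariant} and Proposition~\ref{prop:image}, the rows with $q>0$ are pro-zero, and the row $q=0$ is $\rmH_*(\Gamma^{(m)})$. Therefore, the left vertical map in the commutative square
\[
\xymatrix{
\rmH_*(\Gamma)\ar[r]\ar[d]&\rmH_*(\rmB\!\GL(\Met^\st))\ar[d]\\
\{\rmH_*(\Gamma^{(m)})\}_m\ar[r]&\{\rmH_*(\rmB\!\GL(\Met_m^\st))\}_m
}
\]
is a pro-isomorphism. So are the bottom map, by Proposition~\ref{prop:nilpotent}, and the right vertical map, by Proposition~\ref{prop:ring}. Hence the top map is an isomorphism.

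This holds for every prime field, and therefore with integer coefficients. A homology isomorphism between connected infinite loop spaces is an equivalence. Since the stabilization map is also an isomorphism on $\pi_0$, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:homology}
The groups $\rmH_d(\Gamma;\bbZ)$ and $\rmK_d(\Met)$ are finitely generated. The map $\rmH_d(\Gamma;\bbZ)\to\rmH_d(\Gamma^{(c)};\bbZ)$ is an isomorphism for $d<c$, and the map $\rmK(\Met)\to\rmK(\bbZ)$ is a rational equivalence.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:ring}, we have $\pi_i\Met^\st\cong\pi_{i+1}(\rmH\bbZ\wedge\rmH\bbZ)$ for $i\geqslant1$, and these groups are finite. The homotopy groups of the fiber of $\rmB\!\GL_n(\Met^\st)\to\rmB\!\GL_n(\bbZ)$ are groups of $n\times n$ matrices over them. So the reduced homology groups of the fiber are finite, and they form polynomial coefficient systems. This gives the rational statement. It also gives finite generation, by Dwyer's twisted homological stability theorem~\cite{Dwyer} and the fact that $\GL_n(\bbZ)$ has a classifying space of finite type. The statement about $\Gamma^{(c)}$ follows from Theorem~\ref{thm:main} and Propositions~\ref{prop:ring} and~\ref{prop:nilpotent}.
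\end{proof}

Together with Borel's computation~\cite{Borel}, this proves Theorem~\ref{thmABC:homology}. We close by locating $\rmK(\Met)$ between $\rmK(\bbZ)$ and Waldhausen's $\rmK(\bbS)$.

\begin{remark}
By Proposition~\ref{prop:ring}, the fiber of the unit $\bbS\to\Met^\st$ is the smash square of the fiber of $\bbS\to\rmH\bbZ$. At a prime $p$, it has no homotopy below degree $4p-6$. Theorem~\ref{thm:main} therefore factors the linearization map as
\[
\rmK(\bbS)\longrightarrow\rmK(\Met)\longrightarrow\rmK(\bbZ),
\]
and the first map is $(4p-5)$--connected at $p$. The second map is not an equivalence: by Waldhausen's description of the first relative K-group~\cite[Prop.~1.2]{Waldhausen}, its fiber has $\pi_2\cong\pi_1\Met^\st\cong\bbZ/2$. The rational isomorphism in Theorem~\ref{thmABC:homology} thus fails integrally.
\end{remark}


\end{document}
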